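\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\exit}{\mathbf{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
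\newcommand{\T}{\mathbb{T}}
\newcommand{\hp}{\mathbb{H}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Boundary traces determine planar diffusions]{Boundary traces determine uniformly elliptic diffusions in the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly elliptic diffusion in the closed disc is determined by its boundary trace, up to a change of time and a quasiconformal change of coordinates. The diffusion need not be reversible, have any symmetry, or be generated by a differential operator. Uniform ellipticity means only that it leaves small discs in each direction, and hits the nearby boundary, with probability bounded from below. It follows that a martingale diffusion is determined inside the disc, up to a change of time alone, by the jumps of its trace, and that a diffusion whose trace is a L\'evy process is rotation-invariant in suitable coordinates. The main tool is a representation of signed combinations of excursion measures by real rational functions, composed with quasiconformal maps.
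\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Kwa\'snicki~\cite{k:bt} proved that the boundary traces of shift-invariant diffusions in a half-plane are the L\'evy processes with completely monotone jumps, and that the trace determines the diffusion up to changes of space and time. His proof of uniqueness uses the Fourier transform and the inverse spectral theory of Krein, Eckhardt and Kostenko~\cite{ek}, so it depends entirely on shift-invariance. For reversible diffusions described by a conductivity matrix, the same uniqueness question is Calder\'on's inverse problem; see~\cite{k:hx,ps}. We show that in the plane uniqueness requires neither invariance, nor reversibility, nor coefficients. It follows from continuity of paths and a scale-invariant non-degeneracy condition.

Let $\D$ be the open unit disc, $\T$ its boundary, and $\delta(z) = 1 - |z|$. A \emph{diffusion} is a Hunt process $X(t)$ in $\cD$ with continuous paths and infinite life-time. We write $\pr^z$ for its law when $X(0) = z$, and we put $\tau_U = \inf\{t \ge 0 : X(t) \notin U\}$ and $\zeta = \tau_\D$.

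\begin{definition}
\label{def:diff}
A diffusion is \emph{uniformly elliptic} if there is $\kappa > 0$ such that for all $z \in \D$:
\begin{enumerate}[label=(\alph*)]
\item\label{it:a} $\pr^z(X(\tau_{B(z,r)}) \in I) \ge \kappa$ whenever $0 < r \le \delta(z)/2$ and $I$ is an arc of $\partial B(z,r)$ of angle $\pi/2$;
\item\label{it:b} $\pr^z(\zeta < \tau_{B(z,2\delta(z))}) \ge \kappa$.
\end{enumerate}
A diffusion is \emph{reflecting} if:
\begin{enumerate}[resume*]
\item\label{it:c} it has a boundary local time, that is, a positive continuous additive functional $L(t)$ with $L(\infty) = \infty$, such that almost surely the support of $dL$ is $\{t : X(t) \in \T\}$;
\item\label{it:d} for every arc of $\T$, with positive probability (for some starting point) an excursion of $X(t)$ away from $\T$ begins in this arc.
\end{enumerate}
The \emph{trace} of a reflecting diffusion is $Z(u) = X(L^{-1}(u))$, where $L^{-1}$ is the right-continuous inverse of $L$.
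\end{definition}

Conditions~\ref{it:a} and~\ref{it:b} hold for uniformly elliptic operators with measurable coefficients, in divergence or non-divergence form, and for many weighted operators; see Section~\ref{sec:ex}. Conditions~\ref{it:c} and~\ref{it:d} allow normal, oblique or sticky reflection, as well as additional motion along the boundary.

Two diffusions are said to \emph{agree up to a change of time} if one has the law of the other, time-changed by a strictly increasing continuous additive functional. Neither a change of time nor a homeomorphism of $\cD$ which fixes $\T$ pointwise affects the trace. Our main theorem says that nothing else is lost.

\begin{theorem}
\label{thm:main}
Let $X(t)$ and $\tilde X(t)$ be uniformly elliptic reflecting diffusions whose traces have the same law for every starting point in $\T$. Then there is a unique homeomorphism $h$ of $\cD$, equal to the identity on $\T$, such that $h(X(t))$ and $\tilde X(t)$ agree up to a change of time. The map $h$ is quasiconformal.
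\end{theorem}

To recover the motion inside the disc we only need the jumps of the trace. Let $\omega(z, \cdot)$ be the law of $X(\zeta)$ under $\pr^z$. As $z \to x \in \T$, the suitably normalised measures $\omega(z,\cdot)$ converge to a Radon measure $J_x$ on $\T \setminus \{x\}$, the \emph{jump kernel}; see Section~\ref{sec:harm}. Up to a factor which depends on $x$, it is the intensity of jumps of the trace from $x$.

\begin{theorem}
\label{thm:jump}
Let $X(t)$ and $\tilde X(t)$ be uniformly elliptic diffusions, stopped upon hitting $\T$. Suppose that $J_x$ and $\tilde J_x$ are proportional for every $x \in \T$. Then there is a unique homeomorphism $h$ of $\cD$, equal to the identity on $\T$, such that $h(X(t))$ and $\tilde X(t)$ agree up to a change of time. The map $h$ is quasiconformal.
\end{theorem}

As in~\cite{k:bt}, the martingale property removes the freedom in the choice of coordinates.

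\begin{corollary}
\label{cor:mart}
If both processes in Theorem~\ref{thm:jump} are martingales, then $h$ is the identity. In particular, let $a(z)$ be a measurable, bounded, uniformly positive definite symmetric matrix. Then the jump kernel of a diffusion with generator $\sum a_{ij}(z) \partial_i \partial_j$ in $\D$ determines $a / \tr a$ almost everywhere.
\end{corollary}

We also find that, among uniformly elliptic diffusions, invariance of the kind assumed in~\cite{k:bt} is forced by the trace.

\begin{corollary}
\label{cor:levy}
Suppose that the trace of a uniformly elliptic reflecting diffusion $X(t)$ is a L\'evy process on the group $\T$. Then there is a homeomorphism $h$ of $\cD$, equal to the identity on $\T$, such that $h(X(t))$ agrees with each of its rotations up to a change of time.
\end{corollary}

\begin{remark}
Some non-degeneracy is necessary. Brownian motions on a star with three legs and on a triangle have the same trace on the three outer vertices, if the lengths of the edges are related by the star--triangle transformation; see~\cite{cim}. The dimension matters too: the preprint~\cite{openai} gives distinct bounded measurable conductivities in a three-dimensional ball with equal Dirichlet-to-Neumann operators. Our theorems do not contain the uniqueness theorem of~\cite{k:bt}, which allows degenerate diffusions, and they do not describe which processes occur as traces.
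\end{remark}

Here is the idea of the proof. Start excursions with positive and negative weights from finitely many boundary points. Their signed occupation measure divides $\D$ into domains, and along each interface the fluxes from the two sides cancel. After a quasiconformal change of variable, these domains become the nodal domains of $\im R$ for a rational function $R$, and the flux becomes $|dR|$. We choose the weights so that $R$ looks like the error function near a given point $p$. The flux on one of the interfaces is then almost a point mass at $p$. The poles and the critical points of $R$ can be read off from the jump kernel. Hence the same weights produce a similar picture for the other diffusion, with a point mass at some point $q$, and this gives $\omega(p,\cdot) = \tilde\omega(q,\cdot)$.

The closest earlier results concern the equation $\nabla \cdot \sigma \nabla u = 0$. Nachman~\cite{nachman} solved the planar Calder\'on problem for scalar conductivities with two derivatives, and Astala and P\"aiv\"arinta~\cite{ap} for bounded measurable ones. Astala, Lassas and P\"aiv\"arinta~\cite{alp} proved uniqueness up to a quasiconformal map for bounded, uniformly positive, symmetric matrices $\sigma$, which is the analytic counterpart of Theorem~\ref{thm:main} for that class of reversible diffusions. Certain unbounded conductivities are treated in~\cite{alp2,nrt}. The translation of Calder\'on's problem into the language of trace processes is due to Piiroinen and Simon~\cite{ps}. In the non-reversible case, Cheng and Yamamoto~\cite{cy} recovered a drift of class $L^p$, $p > 2$, added to the Laplace operator. These uniqueness proofs construct exponentially growing solutions of a differential equation, a tool which is not available under Definition~\ref{def:diff}. We know of no earlier result of this kind for diffusions without coefficients.

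Several of our ingredients have precedents. Localisation at a critical point of a holomorphic phase was introduced to inverse problems by Bukhgeim~\cite{bukhgeim}. The nodal pictures of rational functions with real critical points, and the name \emph{net}, come from Eremenko and Gabrielov~\cite{eg}. Interfaces with equal harmonic measures from the two sides are central in Bishop's work~\cite{bishop}, and quasiconformal extensions of doubling measures were applied to elliptic operators in~\cite{cfk}. Sign changes of boundary data of planar media are studied in~\cite{cim,fomin,im}. Condition~\ref{it:a} is a continuous version of the assumptions made for planar random walks in~\cite{blr,chelkak}, and the estimates of Section~\ref{sec:pre} follow the lines familiar from that setting. The reconstruction of a process from its interior part and its boundary data goes back to Motoo~\cite{motoo}.

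Section~\ref{sec:pre} develops the potential theory of uniformly elliptic diffusions. The representation by rational functions is proved in Section~\ref{sec:net}. In Section~\ref{sec:proof} we deduce the two theorems and their corollaries, and Section~\ref{sec:ex} gives examples.

\section{Preliminaries}
\label{sec:pre}

Until Section~\ref{sec:refl}, $X(t)$ is a uniformly elliptic diffusion stopped at time $\zeta$. By~\ref{it:b} and L\'evy's zero--one law, $\zeta$ is finite almost surely. The letters $c$, $C$, $\alpha$ denote positive constants which depend only on $\kappa$; constants with primes may depend on other data. We write $\hp$ for the upper half-plane, $\rho(f) = \int f \, d\rho$, $\|\rho\|$ for the total variation, $\ph_* \rho$ for the image measure, and $\rho\omega = \int \omega(z,\cdot) \rho(dz)$. Measurable means universally measurable.

\subsection{Quasiconformal maps}

We use the following standard facts; see~\cite{ahlfors,aim}.

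\begin{enumerate}[label=(Q\arabic*)]
\item\label{q1} Let $p \in \D$, and let $b$ be measurable on $\D$ with $|b| \le (K-1)/(K+1)$. There is a unique $K$-quasiconformal homeomorphism $\ph$ of $\cD$ with Beltrami coefficient $b$ such that $\ph(0) = p$ and $\ph(1) = 1$. If the coefficients converge in measure, the maps converge uniformly. Two quasiconformal maps with the same coefficient differ by post-composition with a conformal map.
\item\label{q2} Every sequence of $K$-quasiconformal homeomorphisms of $\cD$ which send $0$ to $p$ has a subsequence which converges uniformly, together with the inverses, to such a homeomorphism.
\item\label{q3} A non-zero Radon measure $\nu$ on $\R$ is \emph{doubling} with constant $M$ if $\nu(I) \le M \nu(I')$ for all adjacent intervals of equal length. Its distribution function $F$ is then a homeomorphism of $\R$. The Beurling--Ahlfors extension $E_F$ of $F^{-1}$ is a $K$-quasiconformal homeomorphism of $\overline{\hp}$, where $K$ depends only on $M$. For fixed $M$, the functions $F$ with $F(0) = 0$ and $F(1) = 1$ form a compact set for locally uniform convergence, and the Beltrami coefficient of $E_F$ at each point depends continuously on $F$.
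\end{enumerate}
For the classical theorems on conformal maps used below, see~\cite{pommerenke}.

\subsection{Hitting estimates}

\begin{lemma}
\label{lem:tube}
Let $\Gamma$ be a path of length at most $\ell s$ which starts at $z$, and on which $\delta \ge s$. With $\pr^z$-probability bounded from below in terms of $\kappa$ and $\ell$, an initial piece of $X(t)$ is, after reparametrisation, uniformly within $s/2$ of $\Gamma$.
\end{lemma}

\begin{proof}
Put $r = s/10$ and mark points along $\Gamma$ with spacing at most $r$. Suppose that the process is at a point $w$ whose distance to the next mark is between $2r$ and $3r$. With probability at least $\kappa$ it leaves $B(w,r)$ through the quarter which faces the mark, and then the squared distance drops by at least $r^2$. At most five such steps are needed for each mark.
\end{proof}

By following a curve which goes around an annulus and crosses itself, the process makes a closed loop around the inner disc. This has probability at least $c$, for annuli of a fixed shape whose size is at most comparable to their distance to $\T$.

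\begin{lemma}
\label{lem:hit}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item\label{hit:1} If a closed connected set $F \subset \C$ meets both $\overline{B}(z,s)$ and $\C \setminus B(z,r)$, then the $\pr^z$-probability that $X(t)$ leaves $B(z,r)$ before it hits $F \cup \T$ is at most $C (s/r)^\alpha$.
\item\label{hit:2} Let $x \in \T$, $r \le 1/10$ and $r/10 \le s \le r$. Let $F \subset \D$ be a path which joins $\partial B(x,2r)$ to $\partial B(x,7r)$. With probability at least $c$, the process started at $(1-s)x$ hits $F$ before it leaves $\D \cap B(x,7r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $F$ meets $\overline{B}(w,t)$ and $\C \setminus B(w,10t)$. Then, with probability at least $c$, the process started at $w$ hits $F \cup \T$ before it leaves $B(w,10t)$. Indeed, if $\delta(w) \le 5t$, this follows from~\ref{it:b}. Otherwise the process can make a loop in $B(w,4t) \setminus B(w,2t)$. Apply this at the exit times from the discs $B(z,30^k s)$, with $t = 2 \cdot 30^k s$.

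(ii) By Lemma~\ref{lem:tube} and the strong Markov property, we may start instead from a point within $r/100$ of $(1-4r)x$. With probability at least $c$, the process follows $\partial B(x,4r)$ clockwise until it is within $r/50$ of $\T$, and then hits $\T$ as in~\ref{it:b}. The same is true anticlockwise. The union of a path of the first kind and a path of the second kind separates the ends of $F$ in $\D$. Hence $F$ meets every path of one of the two kinds.
\end{proof}

\subsection{Harmonic functions and the jump kernel}
\label{sec:harm}

A locally bounded measurable function $u$ on an open set $U \subset \D$ is \emph{$X$-harmonic} if $u(z) = \ex^z u(X(\tau_V))$ whenever $V$ is open, $\overline{V} \subset U$ and $z \in V$. The word \emph{harmonic} alone keeps its classical meaning.

If $u$ is $X$-harmonic, $u(X(t \wedge \tau_V))$ is a bounded right-continuous martingale. By optional stopping, it stays above $u(z) - \eps$ with positive probability. Thus
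\begin{equation}
\label{eq:path}
\text{for each $\eps > 0$ there is a path from $z$ to $\partial V$ on which $u > u(z) - \eps$.}
\end{equation}
If $u \ge 0$ is $X$-harmonic in $B(z,2r)$ and $w \in B(z,r)$, then~\eqref{eq:path}, applied at $w$, and Lemma~\ref{lem:hit}\ref{hit:1} give
\[
u(z) \ge \bigl(1 - C (|z-w|/r)^\alpha\bigr) u(w).
\]
Therefore $X$-harmonic functions satisfy the scale-invariant Harnack inequality and H\"older estimate. They obey the maximum principle and are preserved by locally uniform limits. If $\Omega \subset \D$ is a Jordan domain and $\theta$ is continuous on $\partial\Omega$, then by Lemma~\ref{lem:hit}\ref{hit:1} the function
\[
H_\Omega \theta(z) = \ex^z \theta(X(\tau_\Omega))
\]
is the unique $X$-harmonic function with continuous boundary values $\theta$. We write $H = H_\D$. In particular, $z \mapsto \omega(z,\cdot)$ is weakly continuous on $\cD$.

The next lemma is the boundary Harnack principle. We use the box method of~\cite{bb}.

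\begin{lemma}
\label{lem:bhp}
Let $x \in \T$, $r \le 1/10$ and $z_r = (1-r)x$. Let $u, v$ be positive, bounded and $X$-harmonic in $\D \cap B(x,8r)$, with limit $0$ on $\T \cap B(x,8r)$, and with $u(z_r) = v(z_r) = 1$. Then $u \le Cv$ in $\D \cap B(x,r)$. For $s \le r$, the oscillation of $u/v$ in $\D \cap B(x,s)$ is at most $C(s/r)^\alpha$.
\end{lemma}

\begin{proof}
For $|z - x| \le 2r$ we have $u(z) \le C$, by~\eqref{eq:path} and Lemma~\ref{lem:hit}\ref{hit:2}, and $v(z) \ge c (\delta(z)/r)^C$, by the Harnack inequality. For $j \ge 1$ put $r_j = (1 + 1/j) r$ and
\[
M_j = \sup\{u(z)/v(z) : |z-x| \le r_j, \ \delta(z) \ge 2^{-j} r\}.
\]
Then $M_1 \le C$. Take $z$ with $|z-x| \le r_{j+1}$ and $2^{-j-1} r \le \delta(z) < 2^{-j} r$, and run the process until it leaves $B(x,r_j) \cap \{0 < \delta < 2^{-j} r\}$. By repeated use of~\ref{it:b}, it leaves through $\partial B(x,r_j)$ with probability at most $C \exp(-c 2^j / j^2)$. On the rest of the boundary $u \le M_j v$. Hence
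\[
M_{j+1} \le M_j + C 2^{Cj} \exp(-c 2^j / j^2),
\]
which proves the first assertion.

Let $m$ and $M$ be the infimum and the supremum of $u/v$ in $\D \cap B(x,8s)$, where $8s \le r$. One of the functions $Mv - u$, $u - mv$ is at least $(M-m) v/2$ at $z_s$. By the first assertion it is at least $c(M-m) v$ in $\D \cap B(x,s)$. Thus the oscillation decreases by a fixed factor when $8s$ is replaced by $s$.
\end{proof}

Let $e(z)$ be the $\pr^z$-probability of hitting $\overline{B}(0,1/10)$. If $u$ is bounded and $X$-harmonic near $x \in \T$, and has limit $0$ on $\T$ near $x$, then near $x$ it is a difference of two positive functions of this kind. By Lemma~\ref{lem:bhp}, the limit
\[
\partial_x u = \lim_{z \to x} u(z)/e(z)
\]
exists and is continuous in $x$. For $u \ge 0$ as in that lemma, $\partial_x u$ is comparable to $u(z_r)/e(z_r)$. In particular $\partial_x$ commutes with bounded monotone limits.

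A domain $\Omega \subset \D$ is \emph{adjacent} to $x \in \T$ if it contains $\D \cap B(x,r)$ for some $r > 0$. In this case we define a Radon measure $\nu_x^\Omega$ on $\partial\Omega \setminus \{x\}$ by
\[
\nu_x^\Omega(\theta) = \partial_x H_\Omega \theta
\]
for bounded measurable $\theta$ which vanish near $x$. We call it the \emph{flux} from $x$. It describes where the excursions from $x$ leave $\Omega$. Outside any neighbourhood of $x$, it is bounded above and below by multiples of the law of $X(\tau_\Omega)$, for any fixed starting point in $\Omega$. The jump kernel is $J_x = \nu_x^\D$. By the strong Markov property,
\begin{equation}
\label{eq:markov}
J_x = \nu_x^\Omega \omega \qquad \text{on $\T \setminus \{x\}$.}
\end{equation}

\subsection{Conformal images}

\begin{lemma}
\label{lem:conf}
Let $g$ be a conformal map of $\D$ onto $\Omega \subset \D$. Almost surely, $Y(t) = g^{-1}(X(t))$ converges to a point of $\T$ as $t \uparrow \tau_\Omega$, and $X(\tau_\Omega)$ is the radial limit of $g$ at this point. The process $Y(t)$, stopped at that time, is uniformly elliptic, with a constant which depends only on $\kappa$.
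\end{lemma}

\begin{proof}
Let $d = |g'(0)|$. We use the following consequence of the length--area inequality: for each $\eta > 0$ there is $\eps > 0$, independent of $g$, such that
\begin{equation}
\label{eq:wolff}
\operatorname{diam} g^{-1}(\Gamma) \le \eta \quad \text{for every path $\Gamma \subset \Omega$ with $\operatorname{diam} \Gamma \le \eps d$.}
\end{equation}
Since $X(t)$ is continuous, $Y(t)$ converges at $\tau_\Omega$. The assertion about the radial limit is Lindel\"of's theorem.

For condition~\ref{it:a}, let $r \le \delta(w)/2$, and consider the segment of length $6r/5$ from $w$ through the midpoint of the given arc. By Koebe's distortion theorem, $g / |g'(w)|$ is bi-Lipschitz with an absolute constant in the $r/10$-neighbourhood of this segment. So Lemma~\ref{lem:tube} applies to the image of the segment.

For condition~\ref{it:b}, note that for $0 \le w < 1$ the map $\xi \mapsto (\xi + w)/(1 + w\xi)$ sends the $1/4$-neighbourhood of $[0,1]$ into $B(w,2\delta(w))$. We may compose $g$ with any automorphism of $\D$. It is therefore enough to show that, with probability at least $c$, the process $Y(t)$ started at $0$ hits $\T$ inside this neighbourhood.

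For each $\eps > 0$ there is $r < 1$, independent of $g$, and a point $\xi$ such that
\[
|\xi| \le r, \qquad |\xi - 1| < 1/20, \qquad \delta(\xi) |g'(\xi)| < \eps d .
\]
Otherwise, by compactness of the normalised univalent functions, there would be a univalent $g_0$ with $|1/g_0'| \le \delta/\eps$ in $\D \cap B(1,1/20)$. This is impossible, since the holomorphic function $1/g_0'$ cannot vanish on an arc. By Lemma~\ref{lem:tube} and Koebe's theorem, with probability bounded from below in terms of $\kappa$ and $\eps$, the process $Y(t)$ stays within $1/20$ of $[0,\xi]$ until $X(t)$ is within $3\eps d$ of $\partial\Omega$. By Lemma~\ref{lem:hit}\ref{hit:1}, with probability at least $1/2$ the process $X(t)$ then leaves $\Omega$ before it moves by $C\eps d$. By~\eqref{eq:wolff} we can fix $\eps$, depending only on $\kappa$, so that $Y(t)$ moves by less than $1/20$ in this last step.
\end{proof}

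\begin{corollary}
\label{cor:doubling}
Let $\Omega \subset \D$ be simply connected and adjacent to $x$, and let $g : \hp \to \Omega$ be conformal, with $g(\infty) = x$. Then $\nu_x^\Omega = g_* \nu$, where $\nu$ is a doubling measure on $\R$ with constant $C$, and $g$ is defined $\nu$-almost everywhere on $\R$ by vertical limits.
\end{corollary}

\begin{proof}
Identify $\hp$ with $\D$ by the Cayley transform. By Lemma~\ref{lem:conf}, we can take for $\nu$ a positive multiple of the jump kernel of $g^{-1}(X(t))$ at $\infty$. Composing $g$ with an affine map, we need only compare the two unit intervals which meet at $0$. By Lemma~\ref{lem:bhp} and the Harnack inequality, the ratio of their measures is comparable to the ratio of the probabilities that $g^{-1}(X(t))$, started at $i$, ends in them. Both probabilities are at least $c$, by Lemma~\ref{lem:tube} and~\ref{it:b}. All constants are uniform by Lemma~\ref{lem:conf}.
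\end{proof}

In particular $J_x$, and $\omega(z,\cdot)$ for $z \in \D$, have no atoms and charge every arc. From now on, $K$ is the constant which corresponds in~\ref{q3} to the doubling constant of Corollary~\ref{cor:doubling}.

\subsection{Potentials}

Let $G_\Omega f(z) = \ex^z \int_0^{\tau_\Omega} f(X(t)) \, dt$ and $G = G_\D$. A measurable function $f \ge 0$ is \emph{admissible} if it has compact support in $\D$ and $Gf$ is bounded. In this case $Gf$ is $X$-harmonic outside $\supp f$ and tends to $0$ on $\T$. The positive function $f_0(z) = \ex^z \exp(-\zeta)$ satisfies $Gf_0 \le 1$. Hence $f_0 \ind_E$ is admissible for every relatively compact Borel set $E \subset \D$.

Given an open set $V \subset \D$, let $G^k$ be the potential operator of the process which is in addition killed at rate $k$ while in $V$. The Markov property gives
\begin{equation}
\label{eq:kill}
Gf - G^k f = G(k \ind_V G^k f).
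\end{equation}
As $k \to \infty$, the left-hand side increases to $\ex^z Gf(X(T_V \wedge \zeta))$, where $T_V$ is the hitting time of $V$.

\begin{lemma}
\label{lem:charge}
Let $\rho$ be a finite signed measure on $\D$, and let $V \subset \D$ be open, with $\pr^z(T_V = 0) = 1$ for $|\rho|$-almost all $z$. If $\rho(Gf) = 0$ for all admissible $f$ supported in $V$, then $\rho = 0$.
\end{lemma}

\begin{proof}
The $\sigma$-finite measures $\rho^+ G$ and $\rho^- G$ agree on $V$. By~\eqref{eq:kill}, for every admissible $f$ we have $\rho(Gf) = \rho(G^k f) \to 0$. So these measures agree on $\D$. Let $G_\lambda$ be the resolvent of the process killed at $\zeta$. The identity $G_\lambda f = Gf - \lambda G G_\lambda f$ shows that $\rho^+ G_\lambda = \rho^- G_\lambda$. Multiplying by $\lambda$ and letting $\lambda \to \infty$, we get $\rho^+ = \rho^-$.
\end{proof}

\section{Rational functions and nets}
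\label{sec:net}

\subsection{Definitions}

By a \emph{real rational function} we mean a non-constant rational function $R$ which is real on $\T$, and whose poles are simple and lie on $\T$. Its \emph{faces} are the components of $\D \cap \{\im R \ne 0\}$. Each pole has exactly one adjacent face, and by the maximum principle each face is adjacent to a pole. For a face $S$, let $\eps_S$ be the sign of $\im R$ in $S$. Away from the poles, the measure
\[
m_S = \Delta(|\im R| \ind_S)
\]
is $|dR|$ on $\partial S$. The sum $\sum_S \eps_S m_S$ vanishes in $\D$, and on $\T$ it equals the signed measure $dR$, taken anticlockwise.

We call $R$ \emph{chordal} if it has degree $n \ge 2$ and $2n-2$ distinct critical points on $\T$. These are then all its critical points, and they are the points where $dR$ changes sign. Exactly one branch of $\{\im R = 0\}$ enters $\D$ at each of them, none enters elsewhere, and there are no closed branches. So the zero set of $\im R$ in $\D$ consists of $n-1$ disjoint analytic \emph{chords}, which join the critical points in pairs. There are $n$ faces. Each face $S$ is a Jordan domain adjacent to one pole, and $\eps_S R$ maps it conformally onto $\hp$.

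\begin{definition}
\label{def:net}
A \emph{source} is a measure $\mu = \sum_{j=1}^n \lambda_j \delta_{x_j}$ with distinct $x_j \in \T$ and real $\lambda_j \ne 0$. Its \emph{output} is the signed Radon measure $\mu J = \sum_j \lambda_j J_{x_j}$ on $\T \setminus \{x_1, \dots, x_n\}$. A \emph{net} for $\mu$ is a pair $(R,\ph)$, where $\ph$ is a $K$-quasiconformal homeomorphism of $\cD$ and $R$ is a real rational function with poles $\ph^{-1}(x_j)$, such that the adjacent faces $S_1, \dots, S_n$ are distinct and
\begin{equation}
\label{eq:net}
\lambda_j \nu_{x_j}^{\ph(S_j)} = \eps_{S_j} \ph_* m_{S_j}, \qquad j = 1, \dots, n.
\end{equation}
\end{definition}

If we sum~\eqref{eq:net} over $j$, the fluxes cancel in $\D$, and~\eqref{eq:markov} gives
\begin{equation}
\label{eq:output}
\mu J = \ph_* dR.
\end{equation}
If $(R,\ph)$ is a net, then so is $(R \circ M, \ph \circ M)$ for every conformal automorphism $M$ of $\D$.

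\subsection{From rational functions to sources}

\begin{proposition}
\label{prop:exist}
For every chordal function $R$ and every $p \in \D$ there is a source which has a net $(R,\ph)$ with $\ph(0) = p$.
\end{proposition}

\begin{proof}
Let $S_j$ be the faces of $R$, and let $R_j : S_j \to \hp$ be the restriction of $\eps_{S_j} R$. Let $\mathcal{B}$ be the closed convex set of all $b \in L^2(\D)$ with $|b| \le (K-1)/(K+1)$.

Given $b \in \mathcal{B}$, take $\ph$ as in~\ref{q1}. Let $g_j$ be the conformal map of $\hp$ onto the Jordan domain $\ph(S_j)$ which agrees with $\ph \circ R_j^{-1}$ at $0$, $1$ and $\infty$. This domain is adjacent to $x_j = g_j(\infty)$. Let $F_j$ be the distribution function of the measure in Corollary~\ref{cor:doubling}, normalised by $F_j(0) = 0$ and $F_j(1) = 1$. Define $\Psi(b)$ on $S_j$ to be the Beltrami coefficient of $E_{F_j} \circ R_j$. By~\ref{q3} and dominated convergence, $\Psi$ maps $\mathcal{B}$ into a compact subset of $\mathcal{B}$.

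We check that $\Psi$ is continuous. Suppose that $b^{(k)} \to b$. Then $\ph^{(k)} \to \ph$ uniformly, and so, by Rad\'o's theorem on converging Jordan curves, $g_j^{(k)} \to g_j$ uniformly on $\overline{\hp} \cup \{\infty\}$. Fix $j$ and a continuous, compactly supported function $\theta$ on $\R$, and put
\[
u^{(k)} = \bigl(H_{\ph^{(k)}(S_j)} (\theta \circ (g_j^{(k)})^{-1})\bigr) \circ g_j^{(k)}.
\]
By Lemma~\ref{lem:conf}, the H\"older estimate and Lemma~\ref{lem:hit}\ref{hit:1}, these functions are equicontinuous on $\overline{\hp} \cup \{\infty\}$. If $u$ is a limit point, then $u \circ g_j^{-1}$ is $X$-harmonic in $\ph(S_j)$, with boundary values $\theta \circ g_j^{-1}$. Hence $u^{(k)}$ converges to the corresponding function for $b$. For two non-zero functions $\theta \ge 0$, the ratio of their $dF_j^{(k)}$-integrals is the limit at $\infty$ of the ratio of the two functions $u^{(k)}$. By Lemma~\ref{lem:bhp}, this limit is uniform in $k$. Thus $F_j^{(k)} \to F_j$, and so $\Psi(b^{(k)}) \to \Psi(b)$.

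By Schauder's theorem, $\Psi(b) = b$ for some $b$. For this $b$, the maps $\ph$ and $g_j \circ E_{F_j} \circ R_j$ on $S_j$ have the same Beltrami coefficient and the same range, and they agree at three boundary points. Hence they are equal. Since $R_j$ takes $m_{S_j}$ to the Lebesgue measure, we find that $\ph_* m_{S_j} = (g_j)_* dF_j$. This is a positive multiple of $\nu_{x_j}^{\ph(S_j)}$, so~\eqref{eq:net} holds for suitable $\lambda_j$.
\end{proof}

\subsection{From sources to rational functions}

We first construct domains with cancelling fluxes.

\begin{lemma}
\label{lem:balance}
For every source $\sum_j \lambda_j \delta_{x_j}$ there are simply connected domains $\Omega_j \subset \D$, adjacent to $x_j$, such that
\begin{equation}
\label{eq:balance}
\sum_j \lambda_j \nu_{x_j}^{\Omega_j} = 0 \qquad \text{in $\D$.}
\end{equation}
Any two of these domains are disjoint or equal, and $\Omega_i = \Omega_j$ implies $\lambda_i \lambda_j > 0$.
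\end{lemma}

\begin{proof}
The formula $\pi_j(f) = \partial_{x_j} Gf$, for admissible $f$, defines a $\sigma$-finite measure on $\D$ with full support. By monotone convergence, the formula holds for all $f \ge 0$ which vanish near $x_j$ and have bounded potential. Let $\pi = \sum_j \pi_j$ and $q_j = d\pi_j/d\pi$.

\emph{Step 1: $q_j$ has a continuous version.} Let $r < \delta(y)/100$, and let $f, f'$ be admissible functions supported in $\overline{B}(y,r)$, with $\pi(f), \pi(f') > 0$. Let $m(s)$ and $M(s)$ be the minimum and the maximum of $Gf/Gf'$ on $\partial B(y,s)$. By the maximum principle, they also bound this ratio in $\D \setminus B(y,s)$. The Harnack inequality gives $M(2r) \le C m(2r)$. Applied on $\partial B(y,2s)$ to $M(s) Gf' - Gf$ and $Gf - m(s) Gf'$, it gives
\[
M(2s) - m(2s) \le (1-c)(M(s) - m(s)), \qquad 2r \le s \le \delta(y)/4.
\]
It follows that the numbers $\pi_j(f)/\pi_j(f')$, for different $j$, agree up to a factor $1 + C(r/\delta(y))^\alpha$. The same is then true of $\pi_j(f)/\pi(f)$ and $\pi_j(f')/\pi(f')$. Thus the essential oscillation of $q_j$ on $B(y,r)$ is at most $C(r/\delta(y))^\alpha$.

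\emph{Step 2: $q_j(y) \to 1$ as $y \to x_j$.} Let $r = |y - x_j|$ be small. Let $f$ be admissible and supported in $B(y,r/10)$, with $\pi(f) > 0$, and let $M$ be the supremum of $Gf$ on $\D \setminus B(x_j,8r)$. Since $Gf$ vanishes on $\T$, the argument for~\eqref{eq:path} gives a path from $\D \setminus B(x_j,8r)$ to $\supp f$ on which $Gf > M/2$. The process $Gf(X(t))$ is a supermartingale. So Lemma~\ref{lem:hit}\ref{hit:2} shows that $Gf(z) \ge cM$ at $z = (1 - r/10) x_j$. By Lemma~\ref{lem:bhp},
\[
\pi_j(f) \ge cM/e(z), \qquad \pi_i(f) \le C'M \quad \text{for $i \ne j$,}
\]
where $C'$ does not depend on $r$ and $f$. Hence $q_i(y) \le C'' e(z)$, which tends to $0$ with $r$.

\emph{Step 3: cancellation.} Let $q = \sum_j \lambda_j q_j$. By Step~2, a component $\Omega_j$ of $\{q \ne 0\}$ is adjacent to $x_j$, and $q$ has the sign of $\lambda_j$ in it. Apply~\eqref{eq:kill} with $f$ admissible and $V = \{|q| < \eps\}$. For small $\eps$, this set avoids a fixed neighbourhood of each $x_j$. We get
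\begin{align*}
\Bigl| \sum_j \lambda_j \partial_{x_j}(Gf - G^k f) \Bigr| & = |\pi(q \, k \ind_V G^k f)| \le \eps \pi(k \ind_V G^k f) \\
& = \eps \sum_j \partial_{x_j}(Gf - G^k f) \le \eps \pi(f).
\end{align*}
Let $k \to \infty$ and then $\eps \to 0$. For a starting point in $\Omega_j$, the times $T_V \wedge \zeta$ increase to $\tau_{\Omega_j}$, so $Gf - G^k f$ converges to $H_{\Omega_j} Gf$. Both limits are monotone. Therefore $\sum_j \lambda_j \nu_{x_j}^{\Omega_j}(Gf) = 0$. The fluxes are finite on $\D$, so Lemma~\ref{lem:charge}, with $V = \D$, gives~\eqref{eq:balance}.

\emph{Step 4: filling the holes.} Let $\hat\Omega_j$ be the union of the interiors of all Jordan curves in $\Omega_j$. It is a simply connected domain which contains $\Omega_j$. All our domains are connected and reach $\T$, so $\hat\Omega_i$ and $\hat\Omega_j$ are disjoint when $\Omega_i \ne \Omega_j$. The terms of~\eqref{eq:balance} which can charge $\hat\Omega_j$ therefore all have the same sign, and so none of them does. This means that the process started in $\Omega_j$ leaves $\Omega_j$ and $\hat\Omega_j$ at the same time. We can thus replace $\Omega_j$ by $\hat\Omega_j$ without changing the flux.
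\end{proof}

We say that the output of a source \emph{changes sign $2k$ times} if there are $2k$ disjoint closed arcs, avoiding the atoms of the source, whose measures are alternately positive and negative in cyclic order.

\begin{proposition}
\label{prop:net}
A source $\mu$ with $n$ atoms has a net in each of the following cases:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item\label{net:1} $\mu J$ changes sign $2n-2$ times;
\item\label{net:2} some closed arc $A$ which avoids the atoms contains $n-1$ non-overlapping arcs of $\mu J$-measure zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the domains of Lemma~\ref{lem:balance} and write $\nu_j = \nu_{x_j}^{\Omega_j}$. Label the atoms so that $\Omega_1, \dots, \Omega_d$ are the distinct domains. Let $N$ be a union of small open arcs around the atoms, disjoint from the arcs in the hypothesis. For $j \le d$ define
\[
\rho_j = \sum_{i : \Omega_i = \Omega_j} |\lambda_i| \nu_i \quad \text{outside $N$}, \qquad \rho_j = |\lambda_j| \nu_j \quad \text{on $N$}.
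\]
The density of $\rho_j$ with respect to $\nu_j$ is bounded above and below. Let $g_j : \hp \to \Omega_j$ be conformal, with $g_j(\infty) = x_j$. By Corollary~\ref{cor:doubling}, $\rho_j = (g_j)_* dF_j$ for a doubling measure $dF_j$. The map $\chi_j = g_j \circ E_{F_j}$ of $\hp$ onto $\Omega_j$ is quasiconformal. If $d = n$, then $\rho_j = |\lambda_j| \nu_j$, and $\chi_j$ is $K$-quasiconformal.

Let $\psi$ be a quasiconformal homeomorphism of $\cD$ whose Beltrami coefficient is that of $\chi_j^{-1}$ on $\Omega_j$, for $j \le d$, and zero elsewhere. Put $\ph = \psi^{-1}$. Then $f_j = \psi \circ \chi_j$ is a conformal map of $\hp$ onto $S_j = \psi(\Omega_j)$. If $g_j$ has a vertical limit at $s$, then $f_j$ tends to $\psi(g_j(s))$ along a curve which ends at $F_j(s)$. By Lindel\"of's theorem, this is also its vertical limit. Hence
\[
(f_j)_* dt = \psi_* \rho_j.
\]
Let $v_j = \im f_j^{-1}$ in $S_j$, and $v_j = 0$ elsewhere. This function is continuous in $\C \setminus \{\psi(x_j)\}$. For a test function $\eta$ on this set, conformal invariance and Green's formula give
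\[
\int (v_j - \eps)^+ \Delta\eta = \int_{\im w > \eps} (\im w - \eps) \Delta(\eta \circ f_j) = \int_\R \eta(f_j(t + i\eps)) \, dt.
\]
Letting $\eps \to 0$, we obtain
\begin{equation}
\label{eq:riesz}
\Delta v_j = \psi_* \rho_j \qquad \text{in $\C \setminus \{\psi(x_j)\}$.}
\end{equation}

By~\eqref{eq:balance}, \eqref{eq:riesz} and Weyl's lemma, $v = \sum_{j \le d} (\sign \lambda_j) v_j$ is harmonic in $\D$. Write $v = \im R$, with $R$ holomorphic. The function $v$ tends to $0$ on $\T$, except at the points $\psi(x_j)$ with $j \le d$. Near such a point $v = \pm \im f_j^{-1}$, and $f_j^{-1}$ extends by reflection to a function with a simple pole. Thus $R$ extends by reflection to a real rational function of degree $d$. Its faces are $S_1, \dots, S_d$, and $m_{S_j} = \psi_* \rho_j$. By~\eqref{eq:markov} and~\eqref{eq:balance}, we have $\mu J = \ph_* dR$ on $\T \setminus N$.

If $d = n$, then $(R,\ph)$ is a net. In case~(i), $R$ has at least $2n-2$ critical points, because $dR$ does not change sign at a simple pole. So $d = n$. In case~(ii), $R$ has at least $n-1$ critical points in $\psi(A)$, by Rolle's theorem. Choose a M\"obius coordinate $t$ in which $\psi(A) \subset (0,\infty)$ and the poles $-s_j$ are negative. Then
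\[
\frac{dR}{dt} = \sum_{j \le d} \frac{r_j}{(t+s_j)^2} = \int_0^\infty e^{-tu} u \sum_{j \le d} r_j e^{-s_j u} \, du
\]
with real $r_j \ne 0$. By Descartes' rule of signs for exponential sums and for Laplace transforms, this function has at most $d-1$ positive zeros. Again $d = n$.
\end{proof}

\subsection{Concentration at a saddle point}

Let $0 < \beta < \pi$. A \emph{saddle sequence} with angle $\beta$ is a sequence of chordal functions $R_N$ of degree $2N$, indexed by an infinite set of integers $N$, whose poles and critical points form four shrinking clusters:
\begin{itemize}
\item within distance $o(1)$ of each of the points $\pm 1$ there are $N$ critical points;
\item within distance $o(1)$ of each of the points $\pm e^{i\beta}$ there are $N$ poles and $N-1$ critical points.
\end{itemize}
Let $A_N$ be the union of the two shortest arcs which contain the clusters at $1$ and at $-1$.

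\begin{lemma}
\label{lem:model}
There is a saddle sequence with angle $\pi/2$.
\end{lemma}

\begin{proof}
Let $N = 2n+1$ and $1 < t_1 < \dots < t_n < 1 + 1/N$. Put
\[
P(s) = \prod_{j=1}^N (1 - \eps j s)^{-1} \int_0^s \prod_{j=1}^n (t^2 - t_j^2) \, dt.
\]
For small $\eps > 0$, the function $P$ has degree $N$. It has a real critical point near each $\pm t_j$. It has another between any two consecutive poles, since it has constant sign there. These are all of its $2N-2$ critical points. The map $s(z) = 2z/(1+z^2)$ has degree two and critical points $\pm 1$, and $s(e^{it}) = 1/\cos t$. Hence $R_N = P \circ s$ has the required properties if $\eps$ tends to $0$ fast enough with $N$.
\end{proof}

\begin{lemma}
\label{lem:saddle}
Let $R_N$ be a saddle sequence. For large $N$, some chord $\gamma_N$ of $R_N$ joins the two arcs of $A_N$. Let $m_N$ be the measure $|dR_N|$ on $\gamma_N$. Then $m_N / \|m_N\|$ converges weakly to the point mass at $0$, and
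\begin{equation}
\label{eq:small}
\int_{A_N} |dR_N| = o(\|m_N\|).
\end{equation}
\end{lemma}

\begin{proof}
There are $2N$ critical points in $A_N$ and only $2N-2$ others. So some chord has both ends in $A_N$. Its ends lie in different arcs, for otherwise it would cut off a face with no pole.

We know all zeros and poles of $R_N'$. Thus $R_N' = a_N \exp(N \Phi_N)$ in $\D$, where $a_N \ne 0$ and, locally uniformly,
\[
\Phi_N(z) \to \Phi(z) = \log \frac{1 - z^2}{1 - e^{-2i\beta} z^2} = -bz^2 + O(z^4), \qquad b = 1 - e^{-2i\beta}.
\]
Moreover $|\exp \Phi_N| \to |\exp \Phi|$ uniformly on compact subsets of $\cD \setminus \{\pm e^{i\beta}\}$. For $0 < |t| < 1$,
\[
\re \Phi(t) < 0 < \re \Phi(t e^{i\beta}),
\]
and as $t \to 0$ these two quantities behave like $\mp 2 t^2 \sin^2\beta$. By Hurwitz's theorem there are $z_N \to 0$ with $\Phi_N'(z_N) = 0$. Changing $a_N$, we may assume that $\Phi_N(z_N) = 0$. In the variable $\xi = \sqrt{N}(z - z_N)$ we have
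\[
W_N(\xi) := \frac{\sqrt{N}}{a_N} \bigl(R_N(z) - R_N(z_N)\bigr) \to W(\xi) := \int_0^\xi e^{-bt^2} dt,
\]
locally uniformly in $\C$.

The function $R_N$ is real and monotone along $\gamma_N$. So $\|m_N\|$ is the modulus of the integral of $R_N'$ along any path in $\D$ between the ends of $\gamma_N$. Take the horizontal line through $z_N$, joined to these ends by short segments. Laplace's method gives
\begin{equation}
\label{eq:mass}
\int_{\gamma_N} |dW_N| = \frac{\sqrt{N}}{|a_N|} \|m_N\| \to \sqrt{\pi/|b|}.
\end{equation}
Since $|R_N'| \le 2^{-N} |a_N|$ on $A_N$ for large $N$, we obtain~\eqref{eq:small}.

The chord $\gamma_N$ crosses the line $z_N + e^{i\beta} \R$ at a point $w_N$. We claim that $\xi_N = \sqrt{N}(w_N - z_N)$ is bounded. If not, pass to a subsequence with $|\xi_N| \to \infty$ and $w_N \to w$. If $w \ne 0$, the chords cross a fixed small annulus around $w$ on which $\re \Phi_N$ is bounded from below by a positive constant. If $w = 0$, Taylor's formula shows that $N \re \Phi_N \to \infty$ uniformly for $|\xi - \xi_N| \le 1$. Both cases contradict~\eqref{eq:mass}.

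In the variable $\xi$, the chord is a trajectory of a unit vector field $\vartheta_N \overline{W_N'} / |W_N'|$, where $|\vartheta_N| = 1$. Every subsequence has a further subsequence along which $\xi_N$ and $\vartheta_N$ converge. Since $W'$ has no zeros, the chords, parametrised by arc length from $\xi_N$, then converge locally uniformly to a complete trajectory $\Gamma$. Along $\Gamma$, the function $W$ moves monotonically on a straight line, and
\[
\int_\Gamma |dW| \le \sqrt{\pi/|b|}
\]
by~\eqref{eq:mass}. As $|W'|$ is bounded from below on compact sets, $\Gamma$ tends to infinity in both directions. The limits of $W$ at the two ends are therefore distinct finite asymptotic values of $W$. Up to linear changes of variables, $W$ is the error function, and its only finite asymptotic values are $\pm \frac12 \sqrt{\pi/b}$. Hence equality holds in the last display. By~\eqref{eq:mass}, all but an arbitrarily small fraction of $m_N$ lies within distance $O(N^{-1/2})$ of $z_N$.
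\end{proof}

\section{Uniformly elliptic diffusions with the same trace}
\label{sec:proof}

Objects which correspond to $\tilde X(t)$ are marked with a tilde. We use the same constants $\kappa$ and $K$ for both diffusions.

\subsection{Harmonic measures}

\begin{proposition}
\label{prop:points}
Under the assumptions of Theorem~\ref{thm:jump}, for every $p \in \D$ there is $q \in \D$ such that $\omega(p,\cdot) = \tilde\omega(q,\cdot)$.
\end{proposition}

\begin{proof}
Let $R_N$ be the sequence of Lemma~\ref{lem:model}. By Proposition~\ref{prop:exist}, there are sources $\mu_N$ with nets $(R_N,\ph_N)$ for $X(t)$, such that $\ph_N(0) = p$. The jump kernels are proportional. So we can rescale the weights to get sources $\tilde\mu_N$, with atoms at the same points, such that $\tilde\mu_N \tilde J = \mu_N J$ term by term. By~\eqref{eq:output}, this output changes sign $4N-2$ times. By Proposition~\ref{prop:net}\ref{net:1}, $\tilde\mu_N$ has a net $(\tilde R_N, \tilde\ph_N)$ for $\tilde X(t)$. We normalise it by $\tilde\ph_N(0) = 0$. We have
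\[
(\ph_N)_* dR_N = (\tilde\ph_N)_* d\tilde R_N.
\]
Thus $\tilde R_N$ is chordal, and $\tilde\ph_N^{-1} \circ \ph_N$ takes the poles and the critical points of $R_N$ to those of $\tilde R_N$.

By~\ref{q2}, along a subsequence $\ph_N$ and $\tilde\ph_N$ converge uniformly, together with their inverses, to homeomorphisms $\ph$ and $\tilde\ph$. The images of $1, i, -1, -i$ under $\tilde\ph^{-1} \circ \ph$ are four distinct points in the same cyclic order. After composing all nets $(\tilde R_N, \tilde\ph_N)$ with one automorphism of $\D$, we may assume that these points are $1, e^{i\beta}, -1, -e^{i\beta}$. Then $\tilde R_N$ is a saddle sequence as well. Put $q = \tilde\ph(0)$, for the new $\tilde\ph$.

Let $\gamma_N, m_N$ and $\tilde\gamma_N, \tilde m_N$ be as in Lemma~\ref{lem:saddle}, and put $\rho_N = (\ph_N)_* m_N$ and $\tilde\rho_N = (\tilde\ph_N)_* \tilde m_N$. After normalisation, these measures converge weakly to the point masses at $p$ and $q$.

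Let $U_N$ be the component of $\D \setminus \gamma_N$ adjacent to the poles near $i$. Let $I_N = \ph_N(\T \cap \partial U_N)$, and let $\mu_N^+$ be the restriction of $\mu_N$ to $I_N$. Sum~\eqref{eq:net} over the faces contained in $U_N$. The fluxes cancel on all chords except $\gamma_N$, and so, by~\eqref{eq:markov},
\[
\mu_N^+ J = \ind_{I_N} \, \mu_N J \pm \rho_N \omega.
\]
In the same way, using the poles near $e^{i\beta}$, we get
\[
\tilde\mu_N^+ \tilde J = \ind_{\tilde I_N} \, \tilde\mu_N \tilde J \pm \tilde\rho_N \tilde\omega.
\]
The left-hand sides are equal. The arcs $I_N$ and $\tilde I_N$ differ only inside $\ph_N(A_N)$. The identities hold away from the atoms of $\mu_N$, but $\rho_N \omega$ and $\tilde\rho_N \tilde\omega$ do not charge points. Therefore, by~\eqref{eq:small}, for one choice of the sign,
\[
\|\rho_N \omega \mp \tilde\rho_N \tilde\omega\| \le \int_{A_N} |dR_N| = o(\|\rho_N\|).
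\]
Both measures are positive. So for large $N$ the sign is a minus, and $\|\tilde\rho_N\| / \|\rho_N\| \to 1$. Dividing by $\|\rho_N\|$ and passing to the limit, we get $\omega(p,\cdot) = \tilde\omega(q,\cdot)$.
\end{proof}

\subsection{Unique continuation}

To pass from the exit distributions of $\D$ to those of smaller discs, we need a unique continuation property. It also follows from the existence of nets.

\begin{lemma}
\label{lem:ucp}
Let $A$ and $I$ be disjoint closed arcs of $\T$. Let $\mu$ be a finite signed measure on $I$ such that the measure $\int J_x \, \mu(dx)$ vanishes on $A$. Then $\int \partial_x Gf \, \mu(dx) = 0$ for every admissible $f$.
\end{lemma}

\begin{proof}
Suppose, to the contrary, that the integral is equal to $1$. Divide $A$ into $n$ equal arcs $E_1, \dots, E_n$. The map
\[
\Theta(x) = (J_x(E_1), \dots, J_x(E_n), \partial_x Gf) \in \R^{n+1}
\]
is continuous on $I$. Apply Carath\'eodory's theorem to the symmetric set $\Theta(I) \cup -\Theta(I)$. It gives a source $\mu_n = \sum_j \lambda_j \delta_{x_j}$ on $I$ with at most $n+1$ atoms, such that $\|\mu_n\| \le \|\mu\|$ and $\mu_n(\Theta) = \mu(\Theta)$. By Proposition~\ref{prop:net}\ref{net:2}, $\mu_n$ has a net $(R_n,\ph_n)$. We normalise it by $\ph_n(0) = 0$, and pass to a subsequence such that $\ph_n \to \ph$ as in~\ref{q2}.

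Write $\Omega_j = \ph_n(S_j)$ and $w_n = |\im R_n| \ind_\D$. The total flux is
\[
\rho_n = \sum_j |\lambda_j| \nu_{x_j}^{\Omega_j} = (\ph_n)_* \Delta w_n.
\]
Let $F \subset \cD \setminus I$ be compact, and let $u_F(z)$ be the $\pr^z$-probability of hitting $F$. Then
\[
\rho_n(F) \le \|\mu\| \max_{x \in I} \partial_x u_F.
\]
Let $O$ be a bounded domain which meets $\C \setminus \cD$, and whose closure avoids $\ph^{-1}(I)$. For large $n$, the functions $w_n$ are subharmonic in $O$, with uniformly bounded Riesz mass. Write $w_n = h_n - p_n$, where $h_n \ge 0$ is harmonic and $p_n \ge 0$ is a Green potential in $O$. The functions $p_n$ are bounded in $L^1(O)$, and $h_n = p_n$ on $O \setminus \cD$. By the classical Harnack inequality, the sequence $h_n$ is locally bounded in $O$, and so is $w_n$.

By reflection, $\im R_n$ is locally bounded in $\C \setminus \ph^{-1}(I)$, uniformly for large $n$. By~\eqref{eq:output}, $R_n$ takes the same real value at the ends of all the arcs $\ph_n^{-1}(E_i)$, and we may take this value to be $0$. Then $R_n$ is locally bounded too, and every limit function vanishes on the arc $\ph^{-1}(A)$. Hence $R_n \to 0$ locally uniformly in $\C \setminus \ph^{-1}(I)$. It follows that $\rho_n(F) \to 0$ for every compact $F \subset \cD \setminus I$.

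By Lemma~\ref{lem:tube} and~\ref{it:b}, we can choose $F$ so that the process started anywhere in $\supp f$ stays in $F$ up to time $\zeta$ with probability at least $c' > 0$. By the strong Markov property,
\[
G_{\Omega_j} f \le C' H_{\Omega_j} \ind_F, \qquad C' = \|Gf\|_\infty / c'.
\]
We have $Gf = G_{\Omega_j} f + H_{\Omega_j} Gf$, and the fluxes cancel in $\D$. Therefore
\[
1 = \sum_j \lambda_j \partial_{x_j} Gf = \sum_j \lambda_j \partial_{x_j} G_{\Omega_j} f \le C' \rho_n(F) \to 0,
\]
a contradiction.
\end{proof}

\begin{proposition}
\label{prop:ucp}
Let $\rho$ be a finite signed measure on a set $F \subset \D$ which is finite or a circle. If $\rho\omega = 0$, then $\rho = 0$.
\end{proposition}

\begin{proof}
Let $V$ be the component of $\D \setminus F$ which reaches $\T$. By~\ref{it:a} and Blumenthal's zero--one law, the process started in $F$ enters $V$ immediately. By Lemma~\ref{lem:charge}, it is enough to prove that $\rho(Gf) = 0$ when $f$ is admissible and supported in a closed disc contained in $V$.

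Choose a Jordan domain $\Omega \supset \supp f$ with $\overline\Omega \cap F = \varnothing$, bounded by an arc of $\T$ and a closed cross-cut $I$ of $\D$. Let $A \subset \T \cap \partial\Omega$ be a closed arc disjoint from $I$. Fix a non-zero continuous function $\theta_0$ on $\T$, supported in $A$, with $0 \le \theta_0 \le 1$. Functions supported in $A$ are taken to be zero on $I$. Put $w = H_\Omega \theta_0$.

We apply Lemma~\ref{lem:ucp} to the conformal image of the process in $\Omega$, as in Lemma~\ref{lem:conf}. Denote its boundary derivative, read in $\Omega$, by $\partial_x^\Omega$. By that lemma and the Hahn--Banach theorem, the function $x \mapsto \partial_x^\Omega G_\Omega f$ on $I$ is a uniform limit of functions $\partial_x^\Omega H_\Omega \theta$, with $\theta$ continuous and supported in $A$. The function $\partial_x^\Omega w$ is positive and continuous on $I$. So, given $\eps > 0$, we can choose $\theta$ so that $u = G_\Omega f - H_\Omega \theta$ satisfies $|u| \le \eps w$ in $\Omega$ near $I$.

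Extend $u$ and $w$ by zero outside $\overline\Omega$, and consider
\[
W = \eps(H\theta_0 - w) \pm (Gf - H\theta - u).
\]
This function is continuous on $\cD$, zero on $\T$, and $X$-harmonic in $\D \setminus I$. Near $z \in I \cap \D$, it is an $X$-harmonic function minus $\eps w \pm u$, which is non-negative and vanishes at $z$. Thus, for every $z \in \D$,
\[
W(z) \ge \ex^z W(X(\tau_{B(z,r)})) \qquad \text{for small $r$.}
\]
Suppose that $W$ has a negative minimum, and let $z$ be a point of largest modulus at which it is attained. On the outward quarter of $\partial B(z,r)$ we have $W > W(z)$. By~\ref{it:a}, this contradicts the last inequality. Hence $W \ge 0$ for both signs, and so $|Gf - H\theta| \le \eps$ on $F$. Since $\rho(H\theta) = 0$, we get $|\rho(Gf)| \le \eps \|\rho\|$, and $\eps$ was arbitrary.
\end{proof}

\subsection{Stopped diffusions}

We will use the theorem of Blumenthal, Getoor and McKean (Theorem~V.5.1 in~\cite{bg}): two Hunt processes with the same hitting distributions for all compact sets agree up to a change of time.

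\begin{proof}[Proof of Theorem~\ref{thm:jump}]
The map $z \mapsto \omega(z,\cdot)$ is continuous on $\cD$. It is injective on $\D$ by Proposition~\ref{prop:ucp}, and its value is a point mass exactly when $z \in \T$. So it is a homeomorphism onto its range. The same is true of $\tilde\omega$. By Proposition~\ref{prop:points}, used in both directions, the two ranges coincide. Therefore the formula
\begin{equation}
\label{eq:h}
\tilde\omega(h(z),\cdot) = \omega(z,\cdot)
\end{equation}
defines a homeomorphism $h$ of $\cD$ which fixes $\T$ pointwise. Any map with the properties stated in the theorem satisfies~\eqref{eq:h}, which proves uniqueness.

Put $X'(t) = h^{-1}(\tilde X(t))$. This diffusion has the same exit distributions $\omega$ from $\D$ as $X(t)$. Let $B$ be a disc with $\overline{B} \subset \D$. Let $\rho$ and $\rho'$ be the exit distributions from $B$ of $X(t)$ and $X'(t)$, started at $z \in B$. By the strong Markov property,
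\[
\rho\omega = \omega(z,\cdot) = \rho'\omega.
\]
By Proposition~\ref{prop:ucp}, $\rho = \rho'$. Observe both processes at the successive exit times from the discs $B(w, \eps \wedge \delta(w)/2)$, where $w$ is the current position. The two Markov chains have the same law. The polygons which they span approximate the paths within $2\eps$, up to reparametrisation. Hence the paths of $X(t)$ and $X'(t)$ have the same law as unparametrised curves. In particular the hitting distributions are equal, and the processes agree up to a change of time.

It remains to show that $h$ is quasiconformal. Fix $z \in \D$ and a small $r$. Let $m$ and $M$ be the minimum and the maximum of $|h(w) - h(z)|$ on $\partial B(z,r)$, and let the maximum be attained at $w_1$. The connected set $h^{-1}(\overline{B}(h(z),m))$ contains a point $w_0$ with $|w_0 - z| = r/2$. There is a path $F$ from $w_1$ to $\T$ on which $|h - h(z)| \ge M$. Join $z$ to $w_1$ by a segment or a semicircle at distance at least $r/5$ from $w_0$. By Lemmas~\ref{lem:tube} and~\ref{lem:hit}\ref{hit:1}, with probability at least $c$ the process $X(t)$ hits $F$ before it leaves the $r/10$-neighbourhood of this curve. On this event it has made no loop around $w_0$.

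Consequently, with probability at least $c$, the process $\tilde X(t)$ started at $h(z)$ leaves $B(h(z),M)$ without making a loop around $\overline{B}(h(z),m)$. But in every dyadic annulus between the two discs it makes such a loop with conditional probability at least $c$. Thus $M/m \le C$, and $h$ satisfies the metric definition of quasiconformality.
\end{proof}

\subsection{Reflecting diffusions}
\label{sec:refl}

Let $X(t)$ now be uniformly elliptic and reflecting. The measures $\omega(z,\cdot)$, $z \in \D$, have no atoms. By the Markov property at rational times, almost surely no excursion away from $\T$ ends where it began. By~\ref{it:c}, the excursions therefore correspond exactly to the jumps of $Z(u)$.

We use the exit system of Maisonneuve; see~\cite{maisonneuve} and Section~74 in~\cite{sharpe}. By~\ref{it:c}, each point of $\T$ is regular for $\T$. So there are a continuous additive functional $L^*(t)$, carried by $\T$, and $\sigma$-finite measures $\exit^x$ on paths, such that
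\begin{equation}
\label{eq:exit}
\ex^z \sum_s V(s) \Phi(\epsilon_s) = \ex^z \int_0^\infty V(s) \exit^{X(s)}(\Phi) \, dL^*(s)
\end{equation}
for all predictable $V \ge 0$ and measurable $\Phi \ge 0$. The sum is over the times $s$ at which an excursion $\epsilon_s$ begins. Under $\exit^x$, the path is strong Markov at positive times, with the transition function of the stopped diffusion. A continuous path has only finitely many excursions of diameter larger than $r$ in bounded time. Hence, for all $x$ outside a set not charged by $L^*$, the measure $\exit^x$ is carried by paths which start at $x$, and it is finite on the paths which leave $B(x,r)$.

For such $x$, let $a(x)$ be the $\exit^x$-measure of the paths which hit $\overline{B}(0,1/10)$. Let $\Phi$ be a bounded functional of the part of the stopped path after the first exit from $B(x,r)$, equal to zero if there is no exit, and put $u(z) = \ex^z \Phi$. For small $s$, with $\tau = \tau_{B(x,s)}$,
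\[
\exit^x(\Phi) = \exit^x\bigl(u(X(\tau)); \tau < \zeta\bigr), \qquad a(x) = \exit^x\bigl(e(X(\tau)); \tau < \zeta\bigr).
\]
Letting $s \to 0$, we obtain
\begin{equation}
\label{eq:exc}
\exit^x(\Phi) = a(x) \, \partial_x u.
\end{equation}
Thus, up to the factor $a(x)$, the measure $\exit^x$ is determined by the stopped diffusion. The distribution of the endpoint under $\exit^x$ is $a(x) J_x$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eta \in (0,1)$, and let $T_k$ be the time of the $k$-th jump of $Z(u)$ of size larger than $\eta$. Condition on $T_k < \infty$ and on the past up to the beginning of the corresponding excursion, and put $x = Z(T_k^-)$. By~\eqref{eq:exit}, the law of this excursion is $\exit^x$, conditioned to end in $\{y : |y-x| > \eta\}$. By~\eqref{eq:exc}, the law of $Z(T_k)$ is $J_x$, conditioned on this set.

The kernel $J_x$ charges all arcs. So, by~\ref{it:d} and~\eqref{eq:exit}, every arc is charged by the law of $Z(T_k^-)$, for some $k$ and some starting point in $\T$. Since the two traces have the same law, $J_x$ and $\tilde J_x$ are proportional on $\{y : |y-x| > \eta\}$ for a dense set of $x$. By continuity in $x$, this holds for all $x$. Letting $\eta \to 0$, we see that Theorem~\ref{thm:jump} applies to the stopped diffusions. It gives the quasiconformal map $h$, and it also gives uniqueness.

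The diffusion $X'(t) = h^{-1}(\tilde X(t))$ is uniformly elliptic and reflecting. It has the same trace as $X(t)$, and its stopped paths have the same law as unparametrised curves. By~\eqref{eq:exc}, the conditioned excursion laws of the first paragraph are the same for $X(t)$ and $X'(t)$, as laws of unparametrised curves.

By the strong Markov property, what follows the $k$-th excursion depends on the past only through its endpoint. By induction on $k$, conditionally on the whole trace, the excursions at $T_1, T_2, \dots$ are independent. The law of the one which corresponds to a jump from $x$ to $y$ is $\exit^x$, conditioned to end at $y$. As $\eta$ is arbitrary, the trace together with all unparametrised excursions has the same law for $X(t)$ and $X'(t)$. These data determine the order in which points are visited. So the two processes have the same hitting distributions, and they agree up to a change of time.
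\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mart}]
For a martingale, the barycentre of $\omega(z,\cdot)$ is $z$. Hence~\eqref{eq:h} gives $h(z) = z$. A diffusion with generator $\sum a_{ij} \partial_i \partial_j$ is a martingale up to time $\zeta$, and it is uniformly elliptic by Section~\ref{sec:nondiv}. The density of its quadratic covariation matrix with respect to the trace of this matrix is $(a / \tr a)(X(t))$, and a change of time does not affect this relation. So $a / \tr a = \tilde a / \tr \tilde a$ outside a set in which the process spends no time. By the Krylov--Safonov estimate, such a set has Lebesgue measure zero; see Chapter~V in~\cite{bass}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:levy}]
For $w \in \T$, the diffusions $wX(t)$ and $X(t)$ have the same trace. By Theorem~\ref{thm:main}, the rotation of $\T$ by $w$ extends to a homeomorphism $g_w$ of $\cD$ such that $g_w(X(t))$ and $X(t)$ agree up to a change of time. By~\eqref{eq:h}, the measure $\omega(g_w(z),\cdot)$ is the rotation of $\omega(z,\cdot)$ by $w$. Since $z \mapsto \omega(z,\cdot)$ is a homeomorphism onto its range, $w \mapsto g_w$ is a continuous faithful action of $\T$ on $\cD$.

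By Ker\'ekj\'art\'o's theorem, every compact group of homeomorphisms of $\cD$ is conjugate to a group of isometries; see~\cite{kolev}. On $\T$, the conjugating map intertwines rotations with rotations, so it agrees with an isometry. Composing it with the inverse of this isometry, we obtain $h$.
\end{proof}

\section{Examples}
\label{sec:ex}

\subsection{Operators in non-divergence form}
\label{sec:nondiv}

Suppose that, up to time $\zeta$, a diffusion solves the martingale problem for
\[
\mathcal{L} = \sum a_{ij}(z) \partial_i \partial_j + b(z) \cdot \nabla,
\]
where $a$ and $b$ are bounded and measurable, and $a$ is uniformly positive definite. One barrier gives both~\ref{it:a} and~\ref{it:b}. Choose Euclidean coordinates $\xi$, rescaled so that $B(z,r)$ is the unit disc, in which the given quarter of the circle is centred at $(1,0)$. For large $k$, independent of $z$ and of $r \le 2$, the function
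\[
w(\xi) = \exp(k(\xi_1 - 2\xi_2^2))
\]
satisfies $\mathcal{L} w \ge 0$ in $\D \cap B(z,r)$. We have $w(0) = 1$ and $w \le e^k$ in the disc, while $w \le e^{-k/4}$ on the other three quarters of the circle. Optional stopping gives~\ref{it:a}. For~\ref{it:b}, take $r = 2\delta(z)$ and the quarter which faces the nearest point of $\T$. This quarter lies outside $\cD$, so the same estimate bounds from below the probability of hitting $\T$ first.

\subsection{Operators in divergence form}

Conditions~\ref{it:a} and~\ref{it:b} follow from the scale-invariant Harnack inequality and the H\"older estimate at the boundary of a disc. They therefore hold for the diffusion generated by $\nabla \cdot \sigma \nabla$ when $\sigma$ is bounded, measurable and uniformly positive, whether or not it is symmetric. By~\cite{fks}, they also hold when $\sigma$ is symmetric and both of its eigenvalues are comparable to one Muckenhoupt $A_2$ weight. The two diffusions in Theorem~\ref{thm:main} need not belong to the same class: one may be of this type, and the other as in Section~\ref{sec:nondiv}.

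\subsection{Cauchy process and stable processes}

Spitzer~\cite{spitzer} identified the trace of reflecting Brownian motion in a half-plane with the Cauchy process. In the disc, the trace is the Cauchy process wrapped around $\T$. Theorem~\ref{thm:main} gives a converse: every uniformly elliptic reflecting diffusion with this trace is a time-changed quasiconformal image of reflecting Brownian motion.

Let $0 < \alpha < 2$ now be an index of stability, and let $p > 0$ and $q \in \R$. In~\cite{k:bt}, extending~\cite{mo}, an $\alpha$-stable process is realised as the trace of the diffusion in $\hp$ with generator
\[
\tfrac12 (p^2+q^2) y^{2/\alpha-2} \partial_{xx} - q y^{1/\alpha-1} \partial_{xy} + \tfrac12 \partial_{yy}.
\]
In the coordinates $x$ and $\eta = y^{1/\alpha}$, this operator is a multiple of
\[
\alpha^2 (p^2+q^2) \partial_{xx} - 2\alpha q \, \partial_{x\eta} + \partial_{\eta\eta} + \frac{1-\alpha}{\eta} \, \partial_\eta.
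\]
Condition~\ref{it:a}, with $\delta = \eta$, follows from the barrier above. Condition~\ref{it:b} follows from~\ref{it:a} and from invariance under translations and dilations, because the process hits the boundary almost surely. The proof of Lemma~\ref{lem:conf} applies equally to a process in $\hp$, so the Cayley transform turns this diffusion into a uniformly elliptic one in $\D$. By Theorem~\ref{thm:jump}, every diffusion in $\hp$ which satisfies~\ref{it:a} and~\ref{it:b} and has the same jump kernel is, until it hits the boundary, a time-changed homeomorphic image of this one. No shift-invariance has to be assumed.

\end{document}
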